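\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\Hvan}{H^1_{\rm van}}

\begin{document}

\title{Orbit closures of Lefschetz monodromy\\ in non-abelian cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
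\maketitle

\begin{abstract}
The monodromy group of a Lefschetz pencil on a projective surface acts on
the local systems of rank $n$ on a fiber. For pencils of high degree on an
arbitrary surface we describe the Zariski closure of the orbit of every
semisimple local system. For instance, a Zariski dense $\op{SL}_n$-local
system either extends projectively to the surface or has a Zariski dense
orbit. For unitary local systems we also describe the closures in the
classical topology. The same method decides the open orbit conjecture of
Katzarkov, Pantev and Simpson for every connected reductive group.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are complex. Fix a smooth connected projective surface $Z$
and a very ample line bundle $\cO(1)$ on it. Let $C$ be a smooth member, of
genus $g$, of a Lefschetz pencil in $|\cO(k)|$. Let $\Gamma$ be the
monodromy group of the pencil, viewed in the mapping class group of $C$, and put
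\[
\pi=\pi_1(C),\qquad V=\ker[\pi\to\pi_1(Z)].
\]
A \emph{vanishing cycle} is a simple closed curve which is pinched when $C$
moves in $|\cO(k)|$ to a curve with one node. We use the same term for the
elements of $\pi$ freely homotopic to such a curve. By the theorems of
Lefschetz and Zariski, $\pi/V=\pi_1(Z)$ and the vanishing cycles generate
$V$. The group $\Gamma$ permutes them and is generated by the Dehn twists
$T_c$ about them.

On ordinary cohomology every orbit of $\Gamma$ is understood. The space
$H^1(C,\C)$ is the sum of $H^1(Z,\C)$ and the vanishing cohomology, and
$\Gamma$ is Zariski dense in the symplectic group of the second summand
\cite[Section~4.4]{De}. So a class either comes from $Z$, or its orbit is
Zariski dense in a coset of the vanishing cohomology.

Katzarkov, Pantev and Simpson \cite{KPS} looked for a counterpart of this
theorem for the non-abelian cohomology $M_B(C,G)=\op{Hom}(\pi,G)/\!/G$. They
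proved that some orbit is Zariski dense when $G=\op{GL}_n$ with $n$ odd,
$b_1(Z)=0$ and $k$ is large. Banerjee \cite{Ba}, building on \cite{BS2},
has extended this to all surfaces, all semisimple $G$ and all $k\geq7$, and has
proved ergodicity for compact semisimple groups. These results concern a
generic local system and do not determine the orbit of a given one.
Individual orbits have been studied for the full mapping class group: see
\cite{PX,GT} for orbit closures in rank two, and \cite{LL} for finite orbits
in rank small compared to the genus. For automorphisms of free groups see
\cite{CDM}. Our group $\Gamma$ has in general infinite index in the mapping
class group.

We prove the non-abelian statement for every orbit. Let
$\rho:\pi\to\op{GL}_n(\C)$ be semisimple. Let $H$ and $N$ be the Zariski
closures of $\rho(\pi)$ and $\rho(V)$, and let $\fn=\op{Lie}N$. Both groups are
reductive and $N$ is normal in $H$. Let $\tG\subset\op{Aut}(\pi)$ be generated
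by the twists about vanishing cycles which miss the base point. It maps
onto $\Gamma$. Write $O(\rho)$ for the orbit of $\rho$ under $\tG$ and
conjugation by $N$, and $\overline O(\rho)$ for its Zariski closure.

There are two evident invariants. The first is $\rho$ modulo $N$, which is a
representation of $\pi_1(Z)$. For the second, note that $Q=N/[N,N]$ is a
local system on $Z$. If $y:\pi\to H$ is congruent to $\rho$ modulo $N$, then
$x\mapsto y(x)\rho(x)^{-1}$ defines a class $[y/\rho]\in H^1(C,Q)\cong H_1(C,Q)$. Put
\begin{align*}
R(\rho)&=\{y\in\op{Hom}(\pi,H)\mid y\equiv\rho \bmod N,\ \
[y/\rho]\mapsto0\in H_1(Z,Q)\},\\
\Hvan(C,\fn)&=\ker[H^1(C,\fn)\cong H_1(C,\fn)\to H_1(Z,\op{Lie}Q)].
\end{align*}

\begin{thm}\label{A}
There is an integer $k_0$, depending only on $Z$, $\cO(1)$ and $n$, such that
for $k\geq k_0$ and every semisimple $\rho:\pi\to\op{GL}_n(\C)$, the variety
$\overline O(\rho)$ is a union of irreducible components of $R(\rho)$. It is
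smooth at $\rho$, and its tangent space there consists of the cocycles with
class in $\Hvan(C,\fn)$.
\end{thm}

\begin{cor}\label{dichotomy}
Let $k$ be large in terms of $Z$, $\cO(1)$ and $n$.
\begin{description}
\item[(i)] Let $G\subset\op{GL}_n$ be simple and simply connected, and let
$\rho:\pi\to G$ have Zariski dense image. Then either $\rho$ extends to $Z$
modulo the center of $G$, or its $\Gamma$-orbit is Zariski dense in $M_B(C,G)$.
\item[(ii)] A semisimple $\rho$ has finite orbit in $M_B(C,\op{GL}_n)$ if and
only if $\rho(V)$ is finite.
\end{description}
\end{cor}

For unitary local systems there is a similar answer in the classical
topology. In this case let $K\subset U(n)$ be the closure of $\rho(\pi)$. Let
$\Omega$ be the set of smooth points of $\overline O(\rho)$ which lie in
$\op{Hom}(\pi,K)$.

\begin{thm}\label{B}
Let $k$ be large in terms of $Z$, $\cO(1)$ and $n$, and let $\rho:\pi\to U(n)$.
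The classical closure of the orbit of $\rho$ under $\tG$ and conjugation by
$N\cap K$ is the closure of a union of connected components of $\Omega$. In
particular it is semialgebraic. If $K=SU(n)$ and $\rho(V)$ is not central,
then the $\Gamma$-orbit of $\rho$ is dense in $\op{Hom}(\pi,SU(n))/SU(n)$.
\end{thm}

The dense orbit of \cite{KPS} comes from a point with finite orbit at which
the linearized monodromy has an open orbit. Conjecture~4.5(ii) of that paper
predicts such a point for every reductive group. This question is left
aside in \cite{Ba}, where the obstruction coming from $b_1(Z)$ is pointed
out. We answer it completely.

\begin{thm}\label{C}
Let $G$ be a connected reductive group with center of dimension $z$, and let
$k$ be large in terms of $Z$, $\cO(1)$ and $G$. The following are equivalent.
\begin{description}
\item[(i)] Some smooth point of $M_B(C,G)$ is fixed by a subgroup of finite
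index in $\Gamma$ whose Zariski closure has an open orbit on the tangent space.
\item[(ii)] Either $z=0$, or $z=1$ and $b_1(Z)=0$.
\end{description}
\end{thm}

All three theorems rest on one linear statement.

\begin{thm}\label{D}
Let $k$ be large in terms of $Z$, $\cO(1)$ and $d$. For every representation
$\sigma:\pi\to\op{GL}_d(\C)$, the matrices $\sigma(c)$ of the vanishing cycles
have the same linear span as the group $\sigma(V)$.
\end{thm}

Thus a polynomial identity of bounded degree which holds on vanishing cycles
holds on all of $V$. Section~\ref{prelim} uses this twice. Applied to Galois
conjugates of $\rho$, it produces vanishing cycles of infinite order. Applied
to cocycles, it gives an infinitesimal irreducibility theorem.
Section~\ref{proofs} proves Theorem~\ref{D}, with the help of the description
of the monodromy of plane curve singularities by Portilla Cuadrado and
Salter \cite{PS}, and then deduces the other results. Section~\ref{remarks}
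discusses their scope.

\section{Preliminary reductions}\label{prelim}

In this section $\rho$ is semisimple of rank $n$, ``bounded'' means bounded
in terms of $n$, and $k$ is large in terms of $Z$, $\cO(1)$ and $n$. We write
$e=\dim\fn$ and let $\mu$ be the minimal number of generators of $\pi_1(Z)$.

\subsection{The spanning property}

For a representation $\sigma$ of $\pi$ and $X\subset\pi$, let
$\langle X\rangle_\sigma$ be the linear span of $\sigma(X)$. Call a vanishing cycle
$c$ \emph{$\sigma$-full} if some loop in $V$ crosses it exactly once and
\[
\langle V\cap\pi_1(C\setminus c)\rangle_\sigma=\langle V\rangle_\sigma .
\]
Since $V$ is normal, this does not depend on the base point. A
$(\sigma\oplus\sigma')$-full cycle is $\sigma$-full. Section~\ref{pencils}
proves the following form of Theorem~\ref{D}, without using the results of
the present section.

\begin{theo}\label{span}
If $k$ is large in terms of $Z$, $\cO(1)$ and $d$, and $\dim\sigma\leq d$, then
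the $\sigma$-full vanishing cycles span $\langle V\rangle_\sigma$.
\end{theo}

Let $\cV\subset\pi$ be the set of vanishing cycles which are full for the
representation $\fn\oplus\C$, where $\C$ is trivial. It is stable under conjugation.

\begin{lem}\label{transfer}
Let $\pi'\subset\pi$ be a subgroup of bounded index, $\sigma$ a representation
of $\pi'$ of bounded dimension, and $F$ a polynomial of bounded degree in the
entries of $\sigma$. If $F$ vanishes on $\cV\cap\pi'$, it vanishes on $V\cap\pi'$.
\end{lem}

\begin{proof}
The function $F$ is linear in the entries of a bounded sum of tensor powers
of $\sigma$. Its extension by zero to $\pi$ is linear in the entries of the
induced representation $\sigma'$. Apply Theorem~\ref{span} to
$\sigma'\oplus\fn\oplus\C$.
\end{proof}

For the rest of this section, let $H'\subset H$ be the subgroup which acts
on $\fn$ through $\op{Ad}(N^0)$. It contains $H^0$, and $H/H'$ is a finite
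subgroup of $\op{Out}([\fn,\fn])\times\op{GL}_r(\mathbb Z)$, where $r\leq n$ is the
dimension of the center of $N^0$. By Minkowski's theorem
$\pi'=\rho^{-1}(H')$ has bounded index. Put $V'=V\cap\pi'$ and $\cV'=\cV\cap\pi'$.
The Zariski closure of $\rho(V')$ contains $N^0$.

\subsection{Vanishing cycles of infinite order}

For $h\in H$ let $\fl(h)$ be the Lie algebra of the Zariski closure of the
group generated by $h$. The next proof turns the condition of having finite
order into an identity of bounded degree between Galois conjugates. This
device is familiar from the study of torsion points and heights in
cyclotomic fields \cite{BSm,AD}.

\begin{prop}\label{burnside}
The subspaces $\fl(\rho(c))$, for $c\in\cV$, span $\fn$.
\end{prop}

\begin{proof}
Their sum $\fl$ is stable under $H$, so it is an ideal. It is therefore the Lie
algebra of the closed normal subgroup $L$ generated by the corresponding
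connected groups. Every $\rho(c)$ with $c\in\cV$ has finite order in $H/L$.
Suppose that $\fl\neq\fn$.

Assume first that $(N/L)^0$ is a torus. It is central in $H'/L$, so some
character $\psi$ of $H'/L$ is nontrivial on it: take the determinant of a
nontrivial weight space in a faithful representation. The group
$\psi\rho(V')$ is infinite and lies in the finitely generated abelian group
$\psi\rho(\pi')$. Hence some homomorphism $\theta:\C^\times\to\Q$ is nonzero on
it. The homomorphism $\theta\psi\rho$ is an entry of a two dimensional
unipotent representation of $\pi'$. It vanishes on $\cV'$ but not on $V'$,
contrary to Lemma~\ref{transfer}.

Otherwise the quotient $\fs$ of $\fn/\fl$ by its center is nonzero. Let $J$
be its adjoint group, written in a Chevalley basis, and let $\sigma:\pi'\to J$
be the induced representation. Then $\sigma(V')$ is Zariski dense in $J$. By
Selberg's lemma the torsion elements of $\sigma(\pi')$ have only finitely many
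orders. So the eigenvalues of the $\sigma(c)$, $c\in\cV'$, form a finite set
$\Lambda$ of roots of unity. Lemma~\ref{transfer}, applied to
$\sigma\oplus\varphi\sigma$, gives the following.
\begin{itemize}
\item[$(*)$] Let $\varphi\in\op{Aut}(\C)$, and let $a,b$ be bounded positive
integers with $\varphi(\lambda)^a=\lambda^b$ for all $\lambda\in\Lambda$. Then
$\varphi(\sigma(x))^a$ and $\sigma(x)^b$ have the same characteristic
polynomial for all $x\in V'$.
\end{itemize}
Taking $a=b=1$ shows that the characteristic polynomials of the elements of
$\sigma(V')$ have coefficients in the number field $\Q(\Lambda)$.

Now let $a=2^t$ be the least power of $2$ exceeding $\dim\fs$. Choose
$\lambda_0\in\Lambda$ whose order is divisible by the largest possible
power $2^s$. Suppose that $s>t$. For $0\leq j<a$ choose $\varphi_j$ which fixes
the roots of unity of odd order and raises the $2^s$-th roots of unity to
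the power $1+2^{s-t}j$. Then $\varphi_j(\lambda)^a=\lambda^a$ on $\Lambda$.
By $(*)$, the matrices $h_1^a$ and $h_2^a$ have the same characteristic polynomial for
every $(h_1,h_2)$ in the Zariski closure of $(\sigma,\varphi_j\sigma)(V')$.
This closure surjects onto both factors of $J\times J$. It is connected,
because every closed normal subgroup of $J$ is connected. Its $a$-th power
map is thus dominant, and $h_1$ and $h_2$ themselves have the same
characteristic polynomial. So the $a$ distinct numbers
$\varphi_j(\lambda_0)$ are eigenvalues of a single $\sigma(c)$. This
contradicts $a>\dim\fs$.

Hence $s\leq t$. Choose $\varphi$ which squares the roots of unity of odd order.
Then $\varphi(\lambda)^a=\lambda^{2a}$ on $\Lambda$. For $x\in V'$, the set $E$
of eigenvalues of $\sigma(x)^a$ satisfies
$\varphi(E)=\{\lambda^2\mid\lambda\in E\}$ by $(*)$. Since $E$ consists of
algebraic numbers, some power $\varphi^m$ with $m\geq1$ fixes it. So
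$\lambda\mapsto\lambda^{2^m}$ permutes $E$, and the eigenvalues of $\sigma(x)$
are roots of unity. They have degree at most $\dim\fs$ over $\Q(\Lambda)$, so
only finitely many can occur. The trace then takes finitely many values on a
Zariski dense subgroup of $J$, which is impossible.
\end{proof}

\subsection{Infinitesimal irreducibility}

We recall the bending construction \cite{Go1}. Let $c$ be a nonseparating
simple closed curve missing the base point. Then $\pi$ is an HNN extension
of $\pi_1(C\setminus c)$, with a stable letter $b$ which crosses $c$ once and
satisfies $T_c(b)=c^{\pm1}b$. Let $y$ be a representation and let $h$ commute
with $y(c)$. The \emph{bending} $y_h$ agrees with $y$ on $\pi_1(C\setminus c)$
and sends $b$ to $hy(b)$. The representations $y\circ T_c^j$ are exactly the
bendings by powers of $y(c)$.

If $z\in\fn$ is fixed by $\rho(c)$, the derivative of $\rho_{\exp tz}$ is the
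cocycle $\tau_c(z)$ which vanishes on $\pi_1(C\setminus c)$ and equals $z$
on $b$. The trace form $\langle\ ,\ \rangle$ is nondegenerate on $\fn$, and
for the resulting symplectic form on $H^1(C,\fn)$ one has
\begin{equation}\label{pairing}
\omega(u,\tau_c(z))=\pm\langle u(c),z\rangle .
\end{equation}
The class of $\tau_c(z)$ is unchanged when the pair $(c,z)$ is conjugated. We
use the same letter for a cocycle and its class.

Call $c$ \emph{regular} if $\rho(c)$ acts on $\fn$ as a regular semisimple
element of $\op{Ad}(N^0)$. Its fixed space is then a Cartan subalgebra, and we
write $p_c$ for the orthogonal projection onto it.

\begin{prop}\label{irred}
Let $W\subset H^1(C,\fn)$ be a subspace such that, for every nonseparating
vanishing cycle $c$,
\begin{description}
\item[(a)] $\tau_c(z)\in W$ for all $z\in\fl(\rho(c))$;
\item[(b)] if $c$ is regular, then $\tau_c(p_cv(c))\in W$ for all $v\in W$.
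\end{description}
Then $W$ contains $\Hvan(C,\fn)$.
\end{prop}

\begin{proof}
Let $I=H^1(\pi/V,\fn^V)$ be the kernel of the restriction
$H^1(\pi,\fn)\to H^1(V,\fn)$. Then $\dim I\leq\mu e$. Since $\op{Lie}Q$ is the space of
$V$-coinvariants of $\fn$, we have $\Hvan(C,\fn)=I^\perp$. So we must show
that $U=W^\perp$ lies in $I$.

Let $E=Z^1(\pi,\fn)$, and consider the homomorphism
\[
\pi\to\op{Hom}(E,\fn)\rtimes\op{GL}(\fn),\qquad
x\mapsto(u\mapsto u(x),\ \op{Ad}\rho(x)).
\]
Let $\widetilde N$ be the Zariski closure of the image of $V$. The kernel
$\fm$ of $\widetilde N\to\op{Ad}(N)$ is an $H$-stable linear subspace of
$\op{Hom}(E,\fn)$. For $u\in E$ define $\bar u:\fm\to\fn$ by $\bar u(m)=m(u)$.
Its image is an $H$-stable ideal, and $\overline{qu}=q\bar u$ for every
$H$-equivariant endomorphism $q$ of $\fn$. Moreover
\[
\bar u=0\iff u\in I .
\]
Indeed, $\bar u=0$ means that $u|_V$ comes from an algebraic cocycle on the
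reductive group $\op{Ad}(N)$, and these cocycles are the coboundaries.

\medskip\noindent
\emph{Step 1. For $u\in U$ and $v\in W$ we have}
\begin{equation}\label{orth}
\bar u(\ker\bar v)\perp\op{im}\bar v,\qquad
\bar v(\ker\bar u)\perp\op{im}\bar u .
\end{equation}
For $a\in\op{Ad}(N^0)$ write its characteristic polynomial as
$(X-1)^{\op{rk}\fn}\chi_a(X)$, and put
\[
F(a,z,z')=\chi_a(1)\,\langle z,\chi_a(a)z'\rangle .
\]
This is a polynomial of bounded degree. It is zero unless $a$ is regular
semisimple. In that case it equals $\chi_a(1)^2\langle z,p_\ft z'\rangle$, where
$p_\ft$ is the projection onto the Cartan subalgebra $\ft$ fixed by $a$.
By (b) and \eqref{pairing}, $F(\op{Ad}\rho(x),u(x),v(x))$ vanishes for
$x\in\cV'$. By Lemma~\ref{transfer} it vanishes on $V'$. So
$F(a,m(u),m(v))=0$ for all $(m,a)\in\widetilde N$ with $a\in\op{Ad}(N^0)$. For
fixed $a$ the element $m$ ranges over a coset of $\fm$. Taking the quadratic
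part we get
\[
\langle\bar u(m),p_\ft\bar v(m)\rangle=0
\]
for all $m\in\fm$ and all Cartan subalgebras $\ft$. By polarization,
$\bar u(\ker\bar v)$ is orthogonal to every $p_\ft(\op{im}\bar v)$. An ideal is
spanned by its projections to the Cartan subalgebras, so the first half of
\eqref{orth} follows. The second is symmetric.

\medskip\noindent
\emph{Step 2. The images of the $\bar v$, for $v\in W$, span $\fn$.}
Let $q$ be an $H$-equivariant projection of $\fn$ whose kernel is their
span. Take $c\in\cV$ and $z\in\fl(\rho(c))$. By (a) we have
$\overline{\tau_c(qz)}=0$, so $\tau_c(qz)$ is, on $V$, the coboundary of a
vector $w\in\fn$. This vector is fixed by $V\cap\pi_1(C\setminus c)$. As $c$ is
full for $\fn\oplus\C$, it is fixed by $V$. Thus $\tau_c(qz)$ vanishes on $V$,
and in particular on a loop which crosses $c$ once. Hence $qz=0$.
Proposition~\ref{burnside} gives $q=0$.

\medskip\noindent
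\emph{Step 3. A dimension count.}
Choose $v_1,\dots,v_e\in W$ such that the images of the $\bar v_i$ span $\fn$.
By \eqref{orth}, every $\bar u$ with $u\in U$ vanishes on
$\bigcap\ker\bar v_i$, which has codimension at most $e^2$. Therefore
\[
\op{codim}W=\dim U\leq e^3+\mu e .
\]
Suppose that $\bar u\neq0$ for some $u\in U$, and let $q\neq0$ be an
$H$-equivariant projection with kernel $(\op{im}\bar u)^\perp$. By
\eqref{orth}, every $\overline{qv}$ with $v\in W$ vanishes on $\ker\bar u$. So
$\dim qW\leq e^2+\mu e$, and
\[
2g-2\leq\dim H^1(C,q\fn)\leq\dim qW+\op{codim}W\leq e^3+e^2+2\mu e .
\]
Since $e\leq n^2$, this is false for large $k$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{The case of a framed surface}

Let $\Sigma$ be a compact connected oriented surface with boundary, and let
$\phi$ be a framing of it. Write $\op{Mod}(\Sigma,\phi)$ for the group of mapping
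classes which preserve $\phi$ up to homotopy, both relative to $\partial\Sigma$.
An \emph{arc system} is a finite sequence of disjoint oriented properly embedded
arcs with connected complement. A \emph{piece} is a compact connected subsurface
of the interior with one boundary component.

Oriented curves and arcs have winding numbers $\op{wn}$. For two arcs with the
same ends these differ by an integer. We use two standard rules
\cite[Section~2]{CS}:
\[
\op{wn}(T_x\alpha)=\op{wn}(\alpha)+(\alpha\cdot x)\op{wn}(x),\qquad
\op{wn}(\alpha\#x)=\op{wn}(\alpha)+\op{wn}(x)\pm1 .
\]
Here $\alpha\#x$ is the band sum with a disjoint closed curve $x$, and the sign
depends only on the side of $\alpha$ from which the band leaves.

A piece of genus two contains nonseparating curves of every winding number.
Indeed, by the first rule and Euclid's algorithm each of its two handles
contains one of winding number zero. Their band sum $x$ has winding number
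$\pm1$, and we can twist about $x$ a curve which crosses it once.
Consequently, if a piece of genus two is disjoint from $\alpha$ and joined to it
by a path, a band sum along this path can change $\op{wn}(\alpha)$ by any
integer. We call this \emph{adjusting} $\alpha$. Note that band sums with
nonseparating curves in disjoint complementary pieces take an arc system to an
arc system.

The next lemma is an instance of the framed change of coordinates principle
of \cite{CS}.

\begin{lem}\label{change}
Two arc systems with the same ends and winding numbers, whose complements have
genus at least two, differ by an element of $\op{Mod}(\Sigma,\phi)$.
\end{lem}

\begin{proof}
By the classification of surfaces, some diffeomorphism $f$ fixing the boundary
takes the first system to the second. After a homotopy, $f^*\phi$ agrees
with $\phi$ on a regular neighborhood of the first system and of $\partial\Sigma$.
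Let $\Sigma'$ be the complement of this neighborhood. In genus at least two,
the framings with given boundary values form two orbits under the mapping
class group, distinguished by the generalized Arf invariant
\cite[Theorem~2.9]{RW}, \cite[Section~2]{CS}. Altering $\phi$ inside one handle
of $\Sigma'$ produces both values of the Arf invariant of $\Sigma$. So this
invariant also distinguishes the two orbits on $\Sigma'$. It is the same for
$\phi$ and $f^*\phi$. Hence $f$ can be corrected by a diffeomorphism supported
in $\Sigma'$.
\end{proof}

Let $\sigma$ be a local system on $\Sigma$, and write $\sigma(\beta)$ for the
transport along a path $\beta$. Let $A(\beta)$ be the span of the transports
along all paths in $\Sigma$ with the same ends as $\beta$. For a connected
subsurface $P$, let $A(P)$ be the algebra spanned by $\sigma(\pi_1(P))$ at a
point of $P$, and let $a(P)$ be its dimension.

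\begin{prop}\label{local}
Suppose that $\sigma$ has rank at most $d$, and that the genus of $\Sigma$ is
large in terms of $d$ and $\ell$. For every arc system
$\beta_1,\dots,\beta_\ell$, the tensors
\[
\sigma(\gamma\beta_1)\otimes\dots\otimes\sigma(\gamma\beta_\ell),\qquad
\gamma\in\op{Mod}(\Sigma,\phi),
\]
span $A(\beta_1)\otimes\dots\otimes A(\beta_\ell)$.
\end{prop}

\begin{proof}
Put $m=\ell(d^2+1)$ and $f(h)=m(3+5hd^2)$.

\medskip\noindent
\emph{Step 1. Choice of a piece.}
Let $a_h$ be the minimum of $a(P)$ over the pieces of genus $h$. It is
nondecreasing in $h$ and lies between $1$ and $d^2$. So $a_h=a_{f(h)}$ for one
of the first $d^2$ terms $h$ of the sequence $1,f(1),f(f(1)),\dots$. Choose a
piece $P$ of genus $f(h)$ with $a(P)=a_h$. Then every piece of genus $h$
inside $P$ has the same algebra as $P$.

\medskip\noindent
\emph{Step 2. Arcs in $P$.}
Consider at most $m$ paths in $P$ with distinct ends on $\partial P$. We claim
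that the tensor product of their transports is a linear combination of the
tensors of arc systems in $P$ with the same ends and with any prescribed
winding numbers.

Choose an arc system $(\alpha_i)$ in $P$ with these ends. Its complement is
connected and has genus at least $m(2+5hd^2)$. In the complement choose, for
each $i$, one piece of genus two and $d^2$ pieces of genus $5h$, all disjoint.
Join them to $\alpha_i$ by disjoint paths. Use the piece of genus two to adjust
$\alpha_i$ to the prescribed winding number.

In each piece of genus $5h$ take a wedge of $2h$ circles whose regular
neighborhood is a piece of genus $h$, and prolong the joining path to its
vertex. Each circle $x$ then has a band sum with $\alpha_i$ along this path.
There is room for $2h$ further pieces of genus two. Use them to adjust the
circles so that $\op{wn}(\alpha_i\#x)=\op{wn}(\alpha_i)$ for each $x$. The
regular neighborhood of the adjusted wedge is still a piece of genus $h$.

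Fix $i$ and number its $d^2$ wedges in the order in which they are joined to
$\alpha_i$. Let $Y_j$ consist of $1$ and the holonomies of the circles of the
$j$-th wedge, oriented as in the band sum and based at the initial point of
$\alpha_i$. By Step~1, each $Y_j$ generates the algebra $A(P)$. Band sums with at
most one circle from each wedge realize all the transports
\[
\sigma(\alpha_i)\,y_{d^2}\cdots y_1,\qquad y_j\in Y_j ,
\]
without changing the winding number. The spaces
$X_j=\op{span}(Y_j\cdots Y_1)$ increase, starting from $X_0=\C$. If $X_j=X_{j-1}$,
this space is a left $A(P)$-module containing $1$, so it is $A(P)$. Hence
$X_{d^2}=A(P)$. The choices for different $i$ are independent, and the claim follows.

\medskip\noindent
\emph{Step 3. Arcs in $\Sigma$.}
Choose disjoint arcs outside $P$, with ends on $\partial P$, such that $\Sigma$
is a regular neighborhood of their union with $P$. Call them bridges. Join the
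ends of the $\beta_i$ to $\partial P$ by disjoint arcs which miss the bridges.
Let $B_j$ be the span of the holonomies of the loops, based in $P$, which stay
in $P$ except for at most $j$ passages over bridges. Then $B_{j+1}=B_jB_1$, so
$B_{d^2}=A(\Sigma)$. Hence $\bigotimes A(\beta_i)$ is spanned by tuples of paths
which begin and end with the joining arcs and use at most $d^2$ bridges each.

In such a tuple, realize the passages over bridges by disjoint parallel copies.
What remains is at most $m$ paths in $P$ with distinct ends. By Step~2 we may
replace them by arc systems in $P$, with winding numbers chosen so that the
$i$-th completed arc has winding number $\op{wn}(\beta_i)$. The completed arcs
have connected complement, because every complementary region outside $P$
reaches $\partial P$. By Lemma~\ref{change} they are of the form
$(\gamma\beta_i)$.
\end{proof}

Given the arc system, call $\gamma\in\op{Mod}(\Sigma,\phi)$ \emph{good} if the
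holonomies of the loops in $\Sigma\setminus\bigcup\gamma\beta_i$ span $A(\Sigma)$.

\begin{cor}\label{good}
After increasing the bound on the genus, Proposition~\ref{local} holds with
$\gamma$ restricted to good elements.
\end{cor}

\begin{proof}
Extend the arc system by $a(\Sigma)\leq d^2$ arcs $\epsilon_j$ with ends in one short
interval of $\partial\Sigma$, and regard them as loops. Suppose that a linear
form $\lambda$ kills the tensors of all good $\gamma$. Let $\det$ be a nonzero
alternating form of top degree on $A(\Sigma)$. If $\gamma$ is not good, then
$\det$ vanishes on the $\sigma(\gamma\epsilon_j)$. So $\lambda\otimes\det$ kills the
tensors of the extended system for all $\gamma$. By Proposition~\ref{local}, $\lambda=0$.
\end{proof}

\subsection{Lefschetz pencils}\label{pencils}

Theorem~\ref{span} is unaffected by moving $C$ in $|\cO(k)|$, so we may choose a
convenient curve. Let $D=\{s=0\}$ be a smooth member of $|\cO(1)|$. Let
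$f\in H^0(Z,\cO(k))$ cut out a reduced divisor $B$ on $D$, of degree $\nu\geq k$.
For small $\eta\neq0$ take
\[
C=\{s^k=\eta^kf\}.
\]
After the substitution $s=\eta\xi$, these curves specialize at $\eta=0$ to the
smooth curve $\xi^k=f|_D$ in the normal bundle of $D$. So $C$ is smooth, and is
topologically a cyclic cover $p:C\to D$ of degree $k$, totally branched over $B$.
The map $p$ is homotopic in $Z$ to the inclusion. Hence $V_D=\ker p_*$ is
contained in $V$, and $\pi/V_D=\pi_1(D)$. The description is uniform along any
compact path of such pairs $(s,f)$.

Let $\alpha\subset D$ be an embedded arc which meets $B$ exactly in its two ends.
Its preimage consists of $k$ cyclically ordered arcs $\alpha_j$. Let $\Gamma_D$ be
the group generated by the twists about the curves $\alpha_j\cup\alpha_{j+1}$, for
all $\alpha$ and $j$. These curves lie in $V_D$, so $\Gamma_D$ preserves $V_D$ and acts
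trivially on $\pi/V_D$. For a disc $\Delta\subset D$ containing $B$ in its interior,
put $\Sigma_\Delta=p^{-1}(\Delta)$. This is a connected surface of genus
$(k-1)(\nu-2)/2$, and its loops lie in $V_D$.

\begin{lem}\label{model}
For large $k$ the following hold.
\begin{description}
\item[(i)] All the curves $\alpha_j\cup\alpha_{j+1}$ are vanishing cycles. In
particular $\Gamma_D\subset\Gamma$.
\item[(ii)] Every $\Sigma_\Delta$ has a framing $\phi$ such that
$\op{Mod}(\Sigma_\Delta,\phi)$ maps into $\Gamma_D$.
\item[(iii)] The group $V/V_D$ is normally generated in $\pi/V_D$ by vanishing cycles
each of which meets some $\Sigma_\Delta$ in a single nonseparating arc.
\end{description}
\end{lem}

\begin{proof}
(i) Call $\alpha$ contractible if it shrinks to a point along a path of reduced
divisors in $|B|$ ending at a divisor with one double point. We first show that
every arc is contractible; compare \cite{DL} and \cite[Section~7]{BS1}. For large
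$\nu$, every divisor of degree $\nu$ on $D$ is very ample. By Lefschetz theory the
contractible arcs form one orbit of the monodromy of any Lefschetz pencil in
$|B|$ through $B$. Such a pencil persists when $B$ is moved slightly in the
configuration space of $D$. So the set of contractible arcs is locally constant
on this space, and is invariant under the braid group of $D$. That group acts
transitively on isotopy classes of arcs, so every arc is contractible.

For large $k$ the map $H^0(Z,\cO(k))\to H^0(D,\cO(k))$ is onto. We may therefore move
$f$ to $f_0-tf_1$, where $f_0|_D$ has a double zero at a point $q$ and is otherwise
reduced, $f_1(q)\neq0$, $t$ is small, and $\alpha$ is the short arc near $q$. In local
coordinates $(x,s)$ at $q$, the curve $C$ is the level set
\[
\frac{f_0(x,\eta\xi)-\xi^k}{f_1(x,\eta\xi)}=t .
\]
At $\eta=0$ the left side has a singularity of type $A_{k-1}$. Its Milnor fiber is
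the preimage of a neighborhood of $\alpha$. The curves $\alpha_j\cup\alpha_{j+1}$
are vanishing cycles of this singularity, and their twists generate its
monodromy group. For small $\eta\neq0$, perturb the pencil with parameter $t$ to a
Lefschetz pencil in $|\cO(k)|$. Near $q$ this gives a morsification of the
singularity. So these curves are vanishing cycles for $|\cO(k)|$.

(ii) As a branched cover of a disc, $\Sigma_\Delta$ is the Milnor fiber of
$x^\nu-\xi^k$. We use \cite[Theorem~A]{PS}: if an isolated plane curve singularity is
not of type $A$ or $D$ and its Milnor fiber has genus at least five, then its
geometric monodromy group is the full stabilizer of the relative framing given by
the Hamiltonian vector field. The deformation $x^\nu-\varepsilon x-\xi^k$ has $\nu-1$
critical points, all of type $A_{k-1}$, with distinct critical values. Their Milnor
fibers are preimages of neighborhoods of arcs. So the geometric monodromy group
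is generated by twists about curves $\alpha_j\cup\alpha_{j+1}$.

(iii) The group $V/V_D=\ker[\pi_1(D)\to\pi_1(Z)]$ is normally generated by the
vanishing cycles $\delta$ of $|\cO(1)|$. Given one, move $(s,f)$, keeping $D$ smooth
and $B$ reduced, until $s=s_0-ts_1$ with $t$ small. Here $\{s_0=0\}$ has one node $q$,
at which $\delta$ is pinched, $s_1(q)f(q)\neq0$, and $f$ is transverse to
$\{s_0=0\}$. Near $q$, the curve $C$ is the disjoint union of the $k$ level sets
\[
(s_0-\eta\zeta f^{1/k})/s_1=t,\qquad \zeta^k=1 .
\]
Each of these functions has one nondegenerate critical point near $q$, and the
critical values are distinct to first order in $\eta$. So $\delta$ has $k$
homeomorphic lifts, and each lift $c$ is a vanishing cycle. Every component of
the nodal curve has positive degree, so every component of $D\setminus\delta$ meets
$B$. We can thus choose $\Delta$ meeting $\delta$ in one arc, with points of $B$ on
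both sides of it. The two halves of $\Delta$ have connected preimages, glued along
$k\geq2$ arcs, and $c\cap\Sigma_\Delta$ is one of these arcs.
\end{proof}

From now on $\sigma$ is a local system of rank at most $d$ on $C$, and $k$ is so
large that Corollary~\ref{good} applies to every $\Sigma=\Sigma_\Delta$ with $\ell\leq2$.

\begin{lem}\label{max}
Let $\Gamma'$ be $\Gamma$ or $\Gamma_D$, and suppose that $a(\gamma\Sigma)\leq a(\Sigma)$
for all $\gamma\in\Gamma'$. Let $c$ be a simple closed curve with $T_c\in\Gamma'$ which meets
$\Sigma$ in an arc system of one or two arcs. Then every loop obtained from $c$ by
replacing these arcs with paths in $\Sigma$ has holonomy in $A(\Sigma)$.
\end{lem}

\begin{proof}
The holonomy, based at the initial point of one of the arcs, is multilinear in
the transports along the arcs. By Corollary~\ref{good} it suffices to treat
$c'=\gamma c$ with $\gamma$ good. The twist $T_{c'}$ lies in $\Gamma'$ and fixes the
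loops in $\Sigma\setminus c'$. So $A(T_{c'}\Sigma)\supset A(\Sigma)$ at a base point in
$\Sigma\setminus c'$, and the two are equal by maximality. Since $\Sigma\setminus c'$ is
connected, some loop $b$ in $\Sigma$ crosses $c'$ exactly once, on the chosen arc.
Both $b$ and $T_{c'}(b)=c'^{\pm1}b$ have holonomy in $A(\Sigma)$, and so does $c'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{span} and~\ref{D}]
The assertion is unchanged if $\sigma$ is replaced by a $\Gamma$-translate.

\medskip\noindent
\emph{Step 1. For every $\sigma$ and every $\Sigma=\Sigma_\Delta$, some
$\Gamma_D$-translate of $\sigma$ satisfies $A(\Sigma)=\langle V_D\rangle_\sigma$.}
Choose the translate which maximizes $a(\Sigma)$, and put $A=A(\Sigma)$. Cut
$D\setminus\Delta$ into a disc along disjoint arcs $w$. Complete the lifts $w_j$ of
these arcs to loops by paths in $\Sigma$. The complement in $C$ of $\Sigma$ and the
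lifts is a union of discs, each mapping homeomorphically to the disc below. So
$\pi$ is generated by $\pi_1(\Sigma)$ and the $w_j$, and $V_D$ is normally generated by
$\pi_1(\Sigma)$ and the $w_jw_{j+1}^{-1}$.

Prolong $w$ inside $\Delta$ to an arc $\alpha$ between two points of $B$. The curve
$\alpha_j\cup\alpha_{j+1}$ meets $\Sigma$ in two arcs. Their complement is connected,
because $B$ has a third point. Lemma~\ref{max} gives
\[
\sigma(w_j)\,A\,\sigma(w_{j+1})^{-1}\subset A .
\]
It follows that $\sigma(w_jw_{j+1}^{-1})\in A$ and that $\sigma(w_j)$ normalizes $A$. So
$\sigma^{-1}(A)$ is a normal subgroup of $\pi$ which contains $V_D$, as required.

\medskip\noindent
\emph{Step 2. Some $\Gamma$-translate of $\sigma$ satisfies
$A(\Sigma)=\langle V\rangle_\sigma$.}
Choose the translate which maximizes $\dim\langle V_D\rangle_\sigma$. The subgroup
$\Pi=\sigma^{-1}(\langle V_D\rangle_\sigma)$ is normal and contains $V_D$. Further
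translation by $\Gamma_D$ changes neither this dimension nor $\Pi$, since $\Gamma_D$
acts trivially on $\pi/V_D$. Let $c$ and $\Sigma=\Sigma_\Delta$ be as in
Lemma~\ref{model}(iii). By Step~1 we may assume that
$A(\Sigma)=\langle V_D\rangle_\sigma$. Then for all $\gamma\in\Gamma$
\[
a(\gamma\Sigma)\leq\dim\langle\gamma V_D\rangle_\sigma\leq a(\Sigma),
\]
and Lemma~\ref{max} gives $c\in\Pi$. Hence $\Pi\supset V$, that is,
$\langle V_D\rangle_\sigma=\langle V\rangle_\sigma$. Now apply Step~1 once more.

\medskip\noindent
\emph{Step 3.} Let $c=\alpha_1\cup\alpha_2$ for an arc $\alpha\subset\Delta$. This vanishing
cycle is nonseparating in $\Sigma$. Isotope it to the union of a nonseparating arc
and an interval of $\partial\Sigma$. By Corollary~\ref{good}, the holonomies of the
curves $\gamma c$ with $\gamma$ good span $A(\Sigma)=\langle V\rangle_\sigma$. These curves are
vanishing cycles, and they are $\sigma$-full because the loops of $\Sigma$ lie in $V$.
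\end{proof}

\subsection{Orbit closures}

The variety $R(\rho)$ is stable under conjugation by $N$, which changes the cocycle
$y/\rho$ by a coboundary. It is also stable under $\tG$. Indeed, if $y\in R(\rho)$
and $c$ is a vanishing cycle, then $y\circ T_c\equiv y$ modulo $N$. The class
$[y\circ T_c/y]$ is dual to $\pm c\otimes y(c)$, which dies in $H_1(Z,Q)$ because $c$ is
contractible in $Z$. So $\overline O(\rho)\subset R(\rho)$. Differentiating the
definition shows that the tangent vectors to $R(\rho)$ at $\rho$ are cocycles with
class in $\Hvan(C,\fn)$. The same holds at every $y\in R(\rho)$ for which $y(V)$ is
Zariski dense in $N$.

To verify the hypotheses of Proposition~\ref{irred} we pass from Dehn twists to
twist flows, as in Goldman's work \cite{Go2}. In the next lemma $\cF$ is a
$\tG$-invariant subset of $R(\rho)$, and there are two cases. In the algebraic case
$\cF$ is Zariski closed and ``analytic'' means complex analytic. In the unitary case
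$\cF$ is a compact subset of $\op{Hom}(\pi,K)$, ``analytic'' means real analytic, and $N$
is replaced by $N_K=N\cap K$ with its classical topology.

\begin{lem}\label{flow}
Let $Y\subset\cF$ be a connected analytic submanifold and $c$ a nonseparating
vanishing cycle. Suppose that
\begin{equation}\label{diag}
y(c)=h(y)\,t(y)\,h(y)^{-1}\qquad(y\in Y)
\end{equation}
for analytic maps $h,t:Y\to N$, and that the closed subgroup $S$ generated by $t(Y)$ is
diagonalizable. Then $\cF$ contains the bendings of each $y\in Y$ by all elements of
$h(y)Sh(y)^{-1}$. The complex span of the Lie algebra of this group contains
$\fl(y(c))$. If $c$ is regular for $y$, it also contains $p_cv(c)$ for all $v\in T_yY$.
\end{lem}

\begin{proof}
The group $S$ has countably many nontrivial characters. Each of them is trivial on
$t(y)$ only for $y$ in a proper analytic subset of $Y$. So $t(y)$ generates a dense
subgroup of $S$ for a dense set of $y$. For these $y$ the bendings lie in the closure of
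$\{y\circ T_c^j\}$, and the first assertion follows by continuity. The second is
clear. For the third, differentiate \eqref{diag} along $v$:
\[
v(c)=(1-\op{Ad}y(c))(\dot hh^{-1})+\op{Ad}(h)(\dot tt^{-1}).
\]
The last term is fixed by $y(c)$, so it equals $p_cv(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The singular locus of $\overline O(\rho)$ is a proper closed invariant subset, so it
does not contain $\rho$. The tangent space at $\rho$ contains the coboundaries with
values in $\fn$. Let $W$ be its image in $H^1(C,\fn)$. Condition (a) of
Proposition~\ref{irred} holds because $\overline O(\rho)$ contains the Zariski closure of
$\{\rho\circ T_c^j\}$.

Suppose that $c$ is regular, and let $\ft$ be the Cartan subalgebra fixed by $\rho(c)$.
Then $\rho(c)$ is semisimple, and together with $\exp\ft$ it generates a diagonalizable
group. The map
\[
N^0\times\ft\to N,\qquad(h,z)\mapsto h\rho(c)e^zh^{-1},
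\]
is a submersion at $(1,0)$. So \eqref{diag} holds on a neighborhood of $\rho$ in
$\overline O(\rho)$, and Lemma~\ref{flow} gives condition (b).

Therefore $W\supset\Hvan(C,\fn)$, and $\overline O(\rho)$ and $R(\rho)$ have the same
tangent space at $\rho$. As the first is smooth there, they coincide near $\rho$, and hence
near every point of $O(\rho)$. Every component of $\overline O(\rho)$ contains such a point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
In (i), the group $N$ is central or equal to $G$. In the second case
$R(\rho)=\op{Hom}(\pi,G)$, which is irreducible \cite{Li}. In (ii), if $N$ is finite then
so is $R(\rho)$. Otherwise
\begin{equation}\label{dim}
\dim\overline O(\rho)\geq(2g-2-\mu)\dim N>n^2,
\end{equation}
so $O(\rho)$ is not contained in finitely many conjugacy classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $N$ is infinite. The variety $\overline O(\rho)$ has pure dimension
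and is stable under $y\mapsto{}^t\bar y^{-1}$. The set $\Omega$ consists of its smooth
real points. So $\Omega$ is a semialgebraic analytic manifold of real dimension
$\dim\overline O(\rho)$. Let $\Omega^*$ be the set of $y\in\Omega$ with $y(V)$ dense in $N_K$.
Such a $y$ has the same groups $H$ and $N$ as $\rho$. A point lies outside $\Omega^*$ exactly
when $y(V)$ fixes a nonzero vector in some nontrivial irreducible representation of
$N_K$. These are countably many closed analytic conditions. So $\Omega^*$ is residual in
every connected analytic submanifold which it meets.

Fix $y_0\in\Omega^*$, and let $\cF$ be the classical closure of its orbit under $\tG$ and
$N_K$. We show that $\cF$ contains a neighborhood of $y_0$ in $\Omega$. Choose a connected
analytic submanifold $Y\subset\cF\cap\Omega$ which meets $\Omega^*$ and has the largest
possible dimension. If an open subset of $Y$ is deformed analytically inside $\cF$, the
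velocity is tangent to $Y$. Otherwise the deformation would sweep out a larger such
submanifold. In particular the coboundaries are tangent to $Y$.

For a nonseparating vanishing cycle $c$, let $Y_c\subset Y$ be the dense open set on which
the conjugacy class of the centralizer of $y(c)$ in $N_K$ is locally constant. By the slice
theorem, \eqref{diag} holds locally on $Y_c$, with $t$ taking values in the center of
this centralizer. Choose $y\in\Omega^*\cap\bigcap_cY_c$. By Lemma~\ref{flow}, the complex span
of the image of $T_yY$ in cohomology satisfies the hypotheses of Proposition~\ref{irred}
for $y$. So $T_yY\otimes\C$ is the whole tangent space of $\overline O(\rho)$, and $Y$ is open
in $\Omega$. The interior of $\cF\cap\Omega$ is thus nonempty. It is invariant and meets the
orbit of $y_0$, so it contains $y_0$.

Next we show that $\Omega\setminus\Omega^*$ is small. The reduction modulo $N^0$ is constant
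on each component of $\overline O(\rho)$. So for $y\in\Omega$ the group $y(V)$ meets every
component of $N_K$. If $y\notin\Omega^*$, its closure $N'$ therefore has dimension less than
$\dim N$. Let $K'$ be the closure of $y(\pi)$. Up to conjugacy there are countably many
pairs $(K',N')$ of closed subgroups of $K$. For each pair, the conjugates of the
homomorphisms $\pi\to K'$ which send $V$ into $N'$ form a semialgebraic set. Since such a
homomorphism factors through $\pi_1(Z)$ modulo $N'$, this set has dimension at most
\[
2g(\dim N-1)+(\mu+1)n^2 .
\]
By \eqref{dim}, this is at most $\dim\Omega-2$ for large $k$. Hence $\Omega^*$ meets each
component of $\Omega$ in a dense connected set.

Now take $y_0=\rho$. By the second and third paragraphs, applied to each of its points,
the closed subset $\cF\cap\Omega^*$ of $\Omega^*$ is also open. So $\cF\cap\Omega$ is a union of
components of $\Omega$, and it is dense in $\cF$.

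If $K=SU(n)$ and $\rho(V)$ is not central, then $\overline O(\rho)=\op{Hom}(\pi,\op{SL}_n)$. The
irreducible representations in $SU(n)$ lie in $\Omega$. They form a connected dense subset of
$\op{Hom}(\pi,SU(n))$, by \cite{NS} and the irreducibility of the moduli space of semistable
bundles with trivial determinant. The last assertion follows.
\end{proof}

\subsection{Open orbits}

\begin{lem}\label{finite}
Every simple adjoint group has a finite subgroup with trivial centralizer, under
which the Lie algebra is an orthogonal sum of nontrivial, pairwise nonisomorphic
irreducible representations.
\end{lem}

\begin{proof}
For $\op{SO}_{2r+1}$ with $r\geq1$, take the signed permutation matrices of determinant one.
The coordinate lines of $\bigwedge^2\C^{2r+1}$ carry distinct characters of the diagonal
subgroup and are permuted transitively. So the Lie algebra is irreducible. An element of the
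centralizer acts on it by a scalar, and is therefore trivial.

In the other types take the group generated by the extended Weyl group of Tits and the
$m$-torsion of a maximal torus. Here $m$ is so large that the roots are distinct and nontrivial
on this torsion. The irreducible summands are the Cartan subalgebra and the sums of the
root spaces of each length. An element of the centralizer preserves each root space, so
it fixes the Cartan subalgebra, and it acts by one scalar for each length. Call all roots
short in the simply laced case. Some short root is a sum of two short roots, and so is every
long root. Hence the scalars are $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\fz$ be the center of $\fg=\op{Lie}G$. The equivariant map
$M_B(C,G)\to\op{Hom}(\pi,G/[G,G])$ has surjective differential, as one sees by twisting with
central characters. So at a smooth fixed point the tangent space has
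$H^1(C,\C)\otimes\fz$ as an equivariant quotient. If $z\geq2$, the cup product of two components
is a nonconstant invariant polynomial on this quotient. If $z\geq1$ and $b_1(Z)>0$, so is the
cup product of one component with a nonzero class from $Z$. Thus (i) implies (ii).

Assume (ii). Let $F\subset[G,G]$ be the preimage of the product of the groups of
Lemma~\ref{finite}. Its centralizer is the center of $G$, and $\fg^F=\fz$. Since $z\leq1$, the
algebra $\fg$ is an orthogonal sum of pairwise nonisomorphic irreducible $F$-modules.
Collapsing the complement of a piece of genus $h$ in $\Sigma_\Delta$ gives a homomorphism from $\pi$
to a free group of rank $h$ which is onto on $V$. For large $k$ we therefore have a homomorphism
\[
(v,\rho):\pi\to\fg\rtimes F
\]
under which $V$ has Zariski dense image. The class of $\rho$ is a smooth point of $M_B(C,G)$,
with tangent space $H^1(C,\fg)$ \cite{Si}. The stabilizer of $\rho$ has finite index in $\tG$. We
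show that the orbit of $v$ under its Zariski closure is open.

Let $u$ be orthogonal to the tangent space of this orbit. If $c$ is a nonseparating vanishing
cycle with $\rho(c)=1$, then $T_c$ fixes $\rho$ and $v\circ T_c^j=v\pm j\tau_c(v(c))$. So
$\langle u(c),v(c)\rangle=0$ by \eqref{pairing}. Apply Lemma~\ref{transfer} to $\ker\rho$, with
bounds depending on $G$. It gives $\langle u(x),v(x)\rangle=0$ for all $x\in V\cap\ker\rho$. On this
group $(u,v)$ is additive. The span of its image is thus an $F$-stable isotropic subspace of
$\fg\oplus\fg$ which surjects onto the second factor. Such a subspace is the graph of a
skew-symmetric $F$-endomorphism of $\fg$. By Schur's lemma every $F$-endomorphism of $\fg$ is
symmetric, so this one is zero.

Hence $u$ vanishes on $V\cap\ker\rho$. This subgroup has finite index in $V$, so $u|_V$ is a
coboundary. The class of $u$ then lies in $H^1(\pi/V,\fg^F)=H^1(Z,\C)\otimes\fz$, which is zero by (ii).
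\end{proof}

\section{Further remarks}\label{remarks}

\subsection{The symplectic structure}

The proof of Theorem~\ref{A} uses no Hodge theory. The hard Lefschetz theorem adds one fact.
The local system $\fn^V$ on $Z$ has finite monodromy, so $\omega$ is nondegenerate on
$H^1(Z,\fn^V)$ and
\[
H^1(C,\fn)=H^1(Z,\fn^V)\oplus\Hvan(C,\fn).
\]
Thus the tangent space to $\overline O(\rho)$ at $\rho$, taken modulo coboundaries, is symplectic,
as the vanishing cohomology is in the abelian case.

\subsection{Dependence on the rank}

Unlike the bound in \cite{Ba}, the bound $k_0$ has to grow with $n$. In large rank there
are semisimple representations of $\pi$ with infinite image and finite orbit under the whole
mapping class group; see \cite{KS} and \cite[Example~10.2.4]{LL}. For simply connected $Z$ they
violate the conclusion of Corollary~\ref{dichotomy}(ii). Our bound is very large, and we do not
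know its true order of growth.

\subsection{Other families}

Theorem~\ref{A} does not say which components of $R(\rho)$ occur, beyond the one through $\rho$ and
its translates. For finite $H$ this amounts to listing the components of a Hurwitz space over the
linear system. We also do not address the conjectures of \cite{KPS} on arbitrary non-isotrivial
families. Our argument needs the spanning property of Theorem~\ref{span}, and a general family may
have no vanishing cycles at all.

\end{document}
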